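# The Poincaré–Steklov eigenvalues determine the topology and the conformal structure of a generic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every conformal class on every compact surface with boundary, orientable or not, a generic metric is determined by its Poincaré–Steklov eigenvalues among surfaces of all topological types, up to the unavoidable conformal changes in the interior. The information is extracted from a remainder in the eigenvalue asymptotics which decays faster than any power.

## 1. Introduction

### 1.1. The Poincaré–Steklov problem

Throughout, a *surface* $(M,g)$ is a compact connected smooth Riemannian surface with nonempty boundary $\Sigma$. It may have handles, it may be nonorientable, and $\Sigma$ may be disconnected. The Poincaré–Steklov (P-S) problem

$$\Delta U=0\ \text{ in } M,\qquad \partial_\nu U=\sigma U\ \text{ on }\Sigma \tag{1.1}$$

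has eigenvalues $0=\sigma_1<\sigma_2\le\dots$.

The Weyl formula $\sigma_k\sim\pi k/|\Sigma|$ is very robust. M. Karpukhin, J. Lagacé and I. Polterovich [KLP] extended it to Lipschitz boundaries, and G. Rozenblum [R2] proved the corresponding formula for Lipschitz domains of any dimension. So the eigenvalues determine the size of the boundary, and one asks what the further terms reveal.

For smooth surfaces the answer looks discouraging. Let $\lambda_1\le\lambda_2\le\dots$ be the P-S eigenvalues of a disjoint union of discs whose perimeters are the lengths of the components of $\Sigma$. Then

$$\sigma_k=\lambda_k+O(k^{-\infty}), \tag{1.2}$$

see [R1], [E] for the disc and [GPPS] in general. These lengths can be read off from (1.2), and nothing else can. In particular, no term of power order depends on the genus.

Some ambiguity is inevitable. Two surfaces are called *$\sigma$-isometric* if there is a diffeomorphism $\Theta:M\to\tilde M$ with

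$$\Theta^*\tilde g=\rho^2g,\qquad \rho|_\Sigma=1, \tag{1.3}$$

and such surfaces are isospectral. The converse was conjectured by A. Jollivet and V. Sharafutdinov [JS1] for the disc, and in [GPPS] for metrics on any given surface. It is false: Sunada's method gives counterexamples [GHW], and T. Hu, J. Shi and Q. Tang [HST] recently found strictly convex planar ones. E. Malkovich and V. Sharafutdinov [MS] suggested that, on the disc, uniqueness should nevertheless hold generically.

The published positive results concern special surfaces. The round disc is determined by its spectrum among smooth planar domains [E], [GPPS], and so is a circular annulus, by a recent theorem of Y. Jin and Z. Wang [JW]. Isospectral families of simply connected planar domains are compact [JS3]. The determinant of the Dirichlet-to-Neumann operator supplies one conformal invariant [GG], which suffices to find the modulus of an annulus [JW]. We know of no published result that recovers the genus, the orientability, or the conformal class of a general surface. We show that generically all of these can be recovered, together with the metric on the boundary.

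### 1.2. Setting

We allow rough coefficients in the interior. A *conductivity* on $M$ is a bounded measurable field $\mathfrak a$ of symmetric, uniformly positive endomorphisms of $TM$, equal to the identity near $\Sigma$. The P-S problem for $\mathcal L=-\operatorname{div}\mathfrak a\nabla$ is understood variationally, and (1.1) is the case $\mathfrak a=1$.

For a fixed manifold $M$ we consider three Baire spaces, each with the $C^\infty$ topology:

* **(a)** all metrics on $M$;
* **(b)** the metrics in a fixed conformal class;
* **(c)** for planar $M$, the embeddings $M\to\mathbb R^2$, each giving a domain and a metric on $M$.

A property is *generic* if it holds on a countable intersection of open dense sets.

### 1.3. The main result

**Theorem 1.1.** *In each of the spaces (a) and (b), a generic metric $g$ has the following property. Every surface $(\tilde M,\tilde g)$ with the same P-S eigenvalues as $(M,g)$ is $\sigma$-isometric to $(M,g)$.*

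Neither genericity nor any topological condition is required of $(\tilde M,\tilde g)$.

**Theorem 1.2.** *For every $b\ge1$, a generic smooth planar domain with $b$ boundary components is determined by its P-S eigenvalues, up to congruence, among all smooth bounded planar domains.*

The same method recovers an unknown rough medium together with the unknown domain which contains it.

**Theorem 1.3.** *A generic smooth simply connected domain $\Omega\subset\mathbb R^2$ has the following property. Let $\tilde\Omega$ be any smooth bounded planar domain, and let $\mathfrak a$, $\tilde{\mathfrak a}$ be any scalar conductivities on $\Omega$, $\tilde\Omega$. If the two P-S spectra coincide, then a Euclidean isometry carries $\Omega$ to $\tilde\Omega$ and $\mathfrak a$ to $\tilde{\mathfrak a}$.*

*Remark.* By [HST], genericity cannot be omitted. Our generic metrics are not real-analytic at the boundary, and we make no claim about individual explicit surfaces.

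We outline the proof. Along a sparse sequence of frequencies $N$, the length element of a generic boundary consists of a regular part and a very small wave packet of any prescribed shape (Sect. 3). Near $\sigma=N$, the remainder in (1.2) then reproduces the quadratic form of the Dirichlet-to-Neumann operator on this packet (Sect. 4). The main analytic step shows that an isospectral surface must contain a packet at the same frequency (Sect. 5). Here the relevant form is not positive if the surface is nonorientable, and different boundary components may resonate. Comparing packets, we recover the Dirichlet-to-Neumann operator on one component (Sect. 6). The next term of the remainder gives the metric on the other components, and the uniqueness theorems for Calderón's problem finish the proof (Sect. 7).

The comparison of eigenvalues with diagonal matrix elements in the arclength Fourier basis was used for the disc in [JS2]. Formula (4.6) is an analogue of the classical gap asymptotics for Hill's operator. Obtaining generic properties from extremely fast approximation is a familiar device in spectral theory.

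## 2. The variational representation

### 2.1. The operator on the boundary

Let $\Sigma_1,\dots,\Sigma_b$ be the components of $\Sigma$, each with an origin and an orientation. Put $\alpha_\iota=2\pi/|\Sigma_\iota|$ and $\bar\alpha=\max\alpha_\iota$, and let $\alpha$ be the function equal to $\alpha_\iota$ on $\Sigma_\iota$. We parametrize $\Sigma_\iota$ by $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$, with $dx=\alpha_\iota\,ds$. We write

$$(u,v)=\frac1{2\pi}\int_\Sigma u\bar v\,dx,\qquad D=-i\frac d{dx},\qquad\langle t\rangle=1+|t|.$$

The $L_2$ norm is $\|\cdot\|$ and the $H^s$ norm is $\|\cdot\|_s$. For $\mu=(\iota,m)$, let $e_\mu$ equal $e^{imx}$ on $\Sigma_\iota$ and zero elsewhere. Put $-\mu=(\iota,-m)$ and $\lambda_\mu=\alpha_\iota|m|$. The sequence $\lambda_k$ in (1.2) is the increasing rearrangement of the $\lambda_\mu$.

If $\mathcal LU=0$ and $U|_\Sigma=u$, we set $Au=\alpha^{-1}\partial_\nu U$. Thus $2\pi(Au,u)$ is the energy of $U$, and the $\sigma_k$ are the eigenvalues of $\Lambda=\alpha^{1/2}A\alpha^{1/2}$. We have

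$$A=|D|+R,\qquad \Lambda=\alpha|D|+\mathsf R,\qquad \mathsf R=\alpha^{1/2}R\alpha^{1/2},$$

where $R$ has a smooth real symmetric kernel (see Sect. 3.1). We shall work mostly with

$$Q=A-D=(|D|-D)+R. \tag{2.1}$$

Note that $Qe_\mu=Re_\mu$ for $m>0$. On the first component we abbreviate $e_m=e_{(1,m)}$ and $R_{mn}=(Re_n,e_m)$.

Let $P_\ell$ be the projection onto the frequencies $|m|<\ell$, and put

$$\Lambda_\ell=\alpha|D|+P_\ell\mathsf RP_\ell,\qquad V_\ell=\Lambda-\Lambda_\ell.$$

For some $C_0$, the spectrum of $\Lambda_\ell$ on the range of $P_\ell$ lies in $[0,C_0\ell]$, and the eigenvalues of $\Lambda_\ell$ above $C_0\ell$ are the $\lambda_k$, with the same indices. Hence

$$|\sigma_k-\lambda_k|\le\|V_\ell\|\le C\|R(1-P_\ell)\|\qquad\text{if }\lambda_k>C_0\ell. \tag{2.2}$$

This gives (1.2) for any conductivity.

### 2.2. Sums of eigenvalues

Put $\tau(\lambda)=\sum_{\lambda_k>\lambda}(\sigma_k-\lambda_k)$. By (1.2), $\tau(\lambda)=O(\lambda^{-\infty})$.

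**Lemma 2.1.** *The spectrum determines the numbers $\alpha_\iota$, and therefore the function $\tau$. For all $\lambda\geq0$,*

$$\sum_{\lambda_\mu>\lambda}(\mathsf Re_\mu,e_\mu)\le\tau(\lambda). \tag{2.3}$$

*Proof.* The first statement is due to [GPPS]; here is a short argument. We have $\sum_k e^{-t\lambda_k}=\sum_\iota\coth(\alpha_\iota t/2)$. By (1.2), for two isospectral problems the difference of these functions is locally bounded in $\operatorname{Re}t\ge0$. So their poles and residues agree. The first pole on the positive imaginary axis gives the least length and its multiplicity, and one continues by induction.

Next we show that $\sum_k(\sigma_k-\lambda_k)=\operatorname{Tr}\mathsf R$. Choose thresholds tending to infinity and staying at a fixed distance from all $\lambda_k$. By (2.2), the large ones are not eigenvalues of $\alpha|D|+t\mathsf R$ for any $t\in[0,1]$. The $t$-derivative of the sum of the eigenvalues below such a threshold is $\operatorname{Tr}(\mathsf R\Pi_t)$, where $\Pi_t$ is the spectral projection. It tends boundedly to $\operatorname{Tr}\mathsf R$, which proves the identity.

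Subtracting Ky Fan's inequality $\sum_{\lambda_k\le\lambda}\sigma_k\le\sum_{\lambda_\mu\le\lambda}(\Lambda e_\mu,e_\mu)$ from this identity gives (2.3). ∎

## 3. Some geometric considerations

### 3.1. Conformal collars

Fix an interior point of $M$, and take the Dirichlet Green function of the Laplacian with the pole at this point. Near $\Sigma_\iota$, let $t$ be its positive multiple having flux $2\pi$ through $\Sigma_\iota$. Let $\theta$ be the conjugate function, increasing along $\Sigma_\iota$. By Hopf's lemma, $(\theta,t)$ are conformal coordinates in a collar of $\Sigma_\iota$.

On $\Sigma$ we have $\theta=\phi(x)$, where $\phi$ is a diffeomorphism of each component, defined up to additive constants. It depends continuously on $g$ and does not depend on $\mathfrak a$.

In the coordinate $\theta$, the boundary energy is the form of an operator $|D|+R^0$. The function $e^{im\theta-|m|t}$, cut off inside the part of the collar where $\mathfrak a=1$, solves $\mathcal LU=0$ with an exponentially small error supported away from $\Sigma$. The energy estimate and boundary regularity therefore give the second of the relations

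$$Q(v\circ\phi)=\phi'\cdot\big[(|D|-D+R^0)v\big]\circ\phi,\qquad \|R^0e_\mu\|_s\le C_se^{-c|m|}. \tag{3.1}$$

The first is a change of variables. Under this change $|D|$ is modified by an operator with a smooth kernel, proportional to

$$\partial_x\partial_y\log\frac{\sin\frac12(\phi(x)-\phi(y))}{\sin\frac12(x-y)}.$$

So the kernel of $R$ is smooth.

### 3.2. Marked metrics

From now on, $N$ is a large even integer and

$$\varepsilon=\exp(-\log^2N).$$

Thus $N^C\varepsilon^c\to0$ and $e^{-N^c}=o(\varepsilon^C)$ for all $c,C>0$. We consider representations

$$\phi=\phi_*\circ(\mathrm{id}+\psi), \tag{3.2}$$

where $\phi_*$ is a diffeomorphism such that $\phi_*-\mathrm{id}$ is a trigonometric polynomial on each component. By the *degree* of $\phi_*$ we mean the largest degree of these polynomials.

Let $\mathcal F$ be the countable set of trigonometric polynomials on $\Sigma_1$ with coefficients in $\mathbb Q+i\mathbb Q$. For $f\in\mathcal F$, put $\psi^{f,N}=\varepsilon(fe_{-N}+\bar fe_N)$. This real function vanishes outside $\Sigma_1$.

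**Definition 3.1.** The metric $g$ *carries the mark $f$ at frequency $N$* if (3.2) holds with $\phi_*$ of degree at most $N^{1/8}$ and $\|\psi-\psi^{f,N}\|_{C^2}<\varepsilon^{1.9}$, and if

$$|m\alpha_\iota/\alpha_{\iota'}-m'|>\varepsilon^{1/20}\qquad(\iota\ne\iota',\ \ 1\le m\le\varepsilon^{-1/100},\ \ m'\in\mathbb Z). \tag{3.3}$$

The metric is *marked* if it carries every $f\in\mathcal F$ at arbitrarily high frequencies.

**Proposition 3.2.** *Marked metrics are generic in each of the spaces (a), (b), (c).*

*Proof.* For fixed $f$ and $N$ the conditions are open. So it suffices to approximate a given element of the space by elements carrying a given mark $f$ at arbitrarily high frequencies. Almost all tuples of lengths satisfy

$$|m\alpha_\iota/\alpha_{\iota'}-m'|\ge cm^{-2}\qquad(\iota\neq\iota',\ m\ge1). \tag{3.4}$$

This implies (3.3) for large $N$, even after the lengths are changed by $O(\varepsilon)$.

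*Spaces (a), (b).* The coordinate $\theta$ depends only on the conformal class. By a small change of the conformal factor we can therefore give $\phi$ and the lengths any nearby values. Arrange that (3.4) holds and that $\phi=\phi^0$, with $\phi^0-\mathrm{id}$ a trigonometric polynomial. Then replace $\phi^0$ by $\phi^0\circ(\mathrm{id}+\psi^{f,N})$. Since $\psi^{f,N}\to0$ in $C^\infty$, we are done.

*Space (c).* Approximate the boundary curves by analytic ones, and dilate them independently to obtain (3.4). Then $\phi=\phi^0$ is analytic.

One of the functions $-2\varepsilon(\bar fe_N)'$ and $-2\varepsilon(fe_{-N})'$, call it $h$, extends holomorphically to a fixed interior collar of $\Sig_1:=\Sigma_1$ and is $O(e^{-cN})$ on its inner edge. Let $H$ be the Cauchy integral of $h$ over $\Sigma_1$. Moving the contour, we see that $H-h$ on $\Sigma_1$, and $H$ on the other components, are $O(e^{-cN})$ together with their derivatives. The periods of $H\,dz$ are of the same size. We remove them by subtracting simple poles placed in the holes, and define $\Phi$ by $\Phi'=1+H$.

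With a suitable constant of integration, $\Phi\to\mathrm{id}$ in $C^\infty$. On $\Sigma$ we have $|\Phi'|=1-(\psi^{f,N})'+O(\varepsilon^{1.95})$ in $C^2$. Composing the embedding with $\Phi$ preserves $\theta$ and replaces $\phi^0$ by

$$\phi^0(\cdot+c_N)\circ\big(\mathrm{id}+\psi^{f,N}+O(\varepsilon^{1.95})\big),$$

with a constant $c_N=O(\varepsilon)$ on each component. Truncating the Fourier series of $\phi^0(\cdot+c_N)-\mathrm{id}$ at degree $N^{1/8}$ produces an error $O(\exp(-cN^{1/8}))$, which is negligible. ∎

## 4. Operator perturbations

In Sections 4 and 5 the parameters satisfy

$$N^{1/9}\le d\le N^{1/2},\qquad \varepsilon\le\beta\le N^{-100},\qquad \ell=d\log^3N.$$

Constants may depend on the surface, the conductivity and $f$, but not on $N,d,\beta$. We scale the metric so that $\alpha_1=1$.

A *$(d,\beta)$-splitting* is a representation (3.2) with $\phi_*$ of degree at most $d$ and $\|\psi\|_{C^2}\le\beta^{0.99}$. An index $\mu=(\iota,m)$ is *regular* if $\ell\le m\le\beta^{-1/100}$. Higher frequencies will never matter, because smoothness gives

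$$\|Re_\mu\|_1\le C\beta^3|m|^{-10}\qquad(|m|>\beta^{-1/100}). \tag{4.1}$$

### 4.1. Matrix elements

**Lemma 4.1.** *Given a $(d,\beta)$-splitting and regular indices $\mu=(\iota,m)$, $\mu'=(\iota',m')$, we have*

$$\|Re_\mu+imQ(\psi e_\mu)\|_1\le C\beta^{1.9},\qquad\|R(1-P_\ell)\|\le C\beta^{0.95}, \tag{4.2}$$

$$(Re_\mu,e_{\mu'})=mm'\,(Q\psi e_\mu,\psi e_{\mu'})+O(\beta^{2.9}), \tag{4.3}$$

$$(Re_\mu,e_{-\mu'})=-2imm'\,(\psi e_\mu,e_{-\mu'})+O(\beta^{1.9}). \tag{4.4}$$

*Proof.* On the real line, $\phi_*''$ is bounded and $\phi_*'\ge c$. A trigonometric polynomial of degree at most $d$ grows by a factor of at most $e$ in the strip $|\operatorname{Im}x|\le1/d$. Hence on the line $\operatorname{Im}x=1/d$ the derivative $\phi_*'$ is bounded and $c/d\le\operatorname{Im}\phi_*\le C/d$.

Let $v=\exp(im\phi_*^{-1})$ on $\Sigma_\iota$ and $v=0$ elsewhere. Moving the contour to this line in

$$\hat v(k)=\frac1{2\pi}\int e^{imx-ik\phi_*(x)}\phi_*'(x)\,dx,$$

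we find that $|\hat v(k)|\le Ce^{-(m-Ck)/d}$ for $k\ge0$, and $|\hat v(k)|\le Ce^{-(m+c|k|)/d}$ for $k<0$. By (3.1), the function $w_\mu=v\circ\phi=e_\mu e^{im\psi}$ satisfies

$$\|Qw_\mu\|_1\le Cd^3e^{-m/d}\le\beta^{10}.$$

For $y_\mu=e_\mu-w_\mu$, Taylor's formula gives

$$\|y_\mu+im\psi e_\mu\|_2\le Cm^4\|\psi\|^2_{C^2}\le C\beta^{1.94},\qquad\|m\psi e_\mu\|_2\le C\beta^{0.96}.$$

Since $Re_\mu=Qy_\mu+Qw_\mu$, we obtain the first bound in (4.2), and also $\|Re_\mu\|_1\le C\beta^{0.96}$. The second bound follows by estimating the Hilbert–Schmidt norm, using (4.1).

Formula (4.3) follows from

$$(Qe_\mu,e_{\mu'})=(Qy_\mu,y_{\mu'})+(Qw_\mu,e_{\mu'})+(y_\mu,Qw_{\mu'}).$$

For (4.4), use (4.2) and $Qe_{-\mu'}=2m'e_{-\mu'}+Re_{-\mu'}$. ∎

### 4.2. The remainder in the eigenvalue asymptotics

Suppose that (3.3) holds and $\mu$ is regular. Then $\lambda_\mu$ occurs exactly twice in the sequence $\lambda_k$. Let $\sigma_\mu^-\le\sigma_\mu^+$ be the P-S eigenvalues with the same two indices.

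**Lemma 4.2.** *Suppose that (3.3) holds and that a $(d,\beta)$-splitting with $\beta=N^4\varepsilon$ is given. If $\mu$ is regular and $\lambda=\lambda_\mu>2C_0\ell$, then*

$$\frac{\sigma_\mu^++\sigma_\mu^-}2=\lambda+(\mathsf Re_\mu,e_\mu)+\frac{\|\mathsf Re_\mu\|^2}{\lambda}+O\Big(\Big(\frac\ell\lambda+\frac1\ell\Big)\frac{\|Re_\mu\|_1^2}{\lambda}+\varepsilon^{2.7}\Big), \tag{4.5}$$

$$\frac{\sigma_\mu^+-\sigma_\mu^-}2=|(\mathsf Re_\mu,e_{-\mu})|+O(\varepsilon^{1.8}). \tag{4.6}$$

*Proof.* The number $\lambda$ is a double eigenvalue of $\Lambda_\ell$, at a distance $\varrho\ge c\varepsilon^{1/20}$ from the rest of its spectrum. By (4.2), $V=V_\ell$ has norm $O(\beta^{0.95})$. Let $P$ be the projection onto the span of $e_{\pm\mu}$.

The numbers $z=\sigma_\mu^\pm-\lambda$ satisfy $|z|\le\|V\|$ and are eigenvalues of the Schur complement

$$PVP+PV(\lambda+z-P^\perp\Lambda P^\perp)^{-1}P^\perp VP.$$

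Replacing the resolvent by $(\lambda-\Lambda_\ell)^{-1}P^\perp$ changes this matrix by $O(\|V\|^3\varrho^{-2})=O(\varepsilon^{2.7})$. So, with this accuracy, the two numbers are the two eigenvalues of the resulting Hermitian $2\times2$ matrix. Its diagonal entries are equal, since all our operators commute with complex conjugation. Its second summand is $O(\|V\|^2/\varrho)=O(\varepsilon^{1.8})$, which gives (4.6).

For (4.5), put $h=\mathsf Re_\mu$. We have to evaluate $((\lambda-\Lambda_\ell)^{-1}P^\perp h,h)$, and we split $h$ into three parts.

* On the range of $P_\ell$, we have $\lambda(\lambda-\Lambda_\ell)^{-1}=1+O(\ell/\lambda)$.
* For frequencies $|k|\ge\ell$, $|k|\ne m$, on the same component, $m/\big|m-|k|\big|\le\langle k\rangle\le\langle k\rangle^2/\ell$. These frequencies contribute $O(\lambda^{-1}\ell^{-1}\|h\|_1^2)$.
* On the other components, the coefficients of $h$ at regular frequencies and their negatives are $O(\beta^{1.9})$, by (4.3) and (4.4). Together with (4.1), this shows that the frequencies $|k|\ge\ell$ there contribute $O(\varepsilon^3)$, in spite of the small divisors.

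It remains to note that $\|(1-P_\ell)h\|^2\le\ell^{-2}\|h\|_1^2$. ∎

### 4.3. Profiles

Let $N\to\infty$ along a sequence on which (3.3) holds and $(d,N^4\varepsilon)$-splittings are given. Consider the functions $F_N=\varepsilon^{-1}e_N\psi$ on $\Sigma_1$. We say that the splittings have the *profile* $F$, a distribution on $\Sigma_1$, if

$$|\hat F_N(k)|\le C\langle k\rangle^4,\qquad\sum_{k<0}k^4|\hat F_N(k)|^2\le C, \tag{4.7}$$

and $\hat F_N(k)\to\hat F(k)$ for every $k$. The expressions $QFe_j$ and $(QFe_l,Fe_j)$ then make sense by (2.1). If the metric carries the mark $f$ along the sequence, the profile is $f$.

We write $\sigma_n^\pm$ for $\sigma^\pm_{(1,n)}$.

**Lemma 4.3.** *Let the profile be $F$, and fix $j,l\in\mathbb Z$. For $n=N+j$,*

$$R_{n,N+l}=N^2\varepsilon^2\big[(QFe_l,Fe_j)+o(1)\big], \tag{4.8}$$

$$\tfrac12(\sigma_n^++\sigma_n^-)=n+R_{nn}+N\varepsilon^2\big[\|\alpha^{1/2}QFe_j\|^2+o(1)\big]. \tag{4.9}$$

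*For $n=N/2-j$ and $n'=N/2-l$,*

$$R_{-n',n}=-\tfrac i2N^2\varepsilon\big[\hat F(j+l)+o(1)\big],\qquad\sigma_n^+-\sigma_n^-=N^2\varepsilon\big[|\hat F(2j)|+o(1)\big]. \tag{4.10}$$

*Proof.* We have $\psi e_{N+j}=\varepsilon F_Ne_j$. By (2.1) and (4.7), the functions $QF_Ne_j$ are bounded in $H^1$ and converge to $QFe_j$ in $L_2$. Likewise $(QF_Ne_l,F_Ne_j)\to(QFe_l,Fe_j)$. Now apply Lemmas 4.1 and 4.2. ∎

**Lemma 4.4.** *Suppose that $g$ carries the mark $f$ at frequency $N$. Put $\omega(t)=\langle t\rangle^4$ for $t\le0$ and $\omega(t)=\langle t\rangle^{-6}$ for $t\ge0$. Then*

$$|\tau(\lambda)|\le CN^2\varepsilon^2\omega(\lambda-N)+C\varepsilon^{2.6}\qquad(\lambda\ge N^{1/4}). \tag{4.11}$$

*Proof.* Take $d=N^{1/8}$ and $\beta=N^4\varepsilon$. By (1.2), the frequencies above $\beta^{-1/100}$ contribute $O(\varepsilon^3)$ to $\tau$. To the remaining ones we apply (4.5), (4.2) and (4.3). Replacing $\psi$ by $\psi^{f,N}$ there costs $O(\varepsilon^{2.7})$ per term. In particular, the terms from the components other than $\Sigma_1$ are of this size.

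On $\Sigma_1$, put $j=m-N$, so that $\psi^{f,N}e_m=\varepsilon(fe_j+\bar fe_{m+N})$. For $j\le0$ we have

$$|(Qfe_j,fe_j)|\le C\langle j\rangle,\qquad\|Qfe_j\|_1\le C\langle j\rangle^2.$$

For $j\ge0$ both quantities are $O(\langle j\rangle^{-\infty})$, and the same is true with $\bar f$ in place of $f$. So, up to $O(\varepsilon^{2.7})$, the quantity $|\sigma_m^++\sigma_m^--2m|$ is at most $CN^2\varepsilon^2\langle j\rangle^3$ for $j\le0$, and at most $CN^2\varepsilon^2\langle j\rangle^{-7}$ for $j\ge0$. Summation gives (4.11). ∎

## 5. Spectral estimates for the unknown surface

Here we reverse Lemma 4.4. The surface and the conductivity in this section are arbitrary.

**Proposition 5.1.** *Suppose that (3.3) and (4.11) hold along a sequence $N\to\infty$, with a fixed constant $C$. Then along a subsequence there are $(N^{1/2},N^4\varepsilon)$-splittings having a profile.*

Let $\eta_d$ be the part of the Fourier series of $\phi-\mathrm{id}$ with frequencies $|k|>d$. We use the splitting (3.2) with $\phi_*=\phi-\eta_d$. The functions $\psi$ are then bounded in every $C^s$, uniformly for large $d$, and

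$$\eta_d=\phi_*'\psi+O(\psi^2),\qquad\|\psi\|\le C\|\eta_d\|. \tag{5.1}$$

If $\|\eta_d\|\le\beta$, interpolation shows that this is a $(d,\beta)$-splitting. Moreover, $|(\psi,e_\mu)|\le C\beta^3|m|^{-10}$ for $|m|>\beta^{-1/100}$.

### 5.1. A weighted inequality

The form of $Q$ need not be positive. It becomes coercive after averaging over frequency shifts with a slowly varying weight.

**Lemma 5.2.** *There is $\delta\in(0,1]$ such that the following holds for large $N$. Let $\|\eta_d\|\le\beta$, and let $w$ be a positive continuous nondecreasing function on $[0,\infty)$ with*

$$w(\lambda)\le\langle\lambda\rangle^4,\qquad w(3\bar\alpha\ell)\le\beta^3,\qquad w(\lambda+t)\le(1+\delta t)^{11}w(\lambda)\quad(0\le t\le\bar\alpha\ell).$$

*Then*

$$\sum_{\mu:\ m>0}m^2w(\lambda_\mu)|(\psi,e_\mu)|^2\le C\int_0^\infty|\tau|\,dw+C\beta^{2.8}. \tag{5.2}$$

*Proof.* Integrate (2.3) against $dw$. The indices $\mu$ and $-\mu$ contribute equally, and the frequencies $|m|<\ell$ and $|m|>\beta^{-1/100}$ contribute $O(\beta^3)$. By (4.3),

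$$2\sum_{\mu\text{ regular}}\alpha_\iota m^2w(\lambda_\mu)\,(Q\psi e_\mu,\psi e_\mu)\le\int|\tau|\,dw+C\beta^{2.8}. \tag{5.3}$$

Fix a component, and put $W(m)=m^2w(\alpha_\iota m)$. The $k$-th Fourier coefficient of $\psi e_\mu$ has modulus $|\hat\psi(m-k)|$. Since $R$ is smoothing and $R=P_\ell RP_\ell+O(\beta^{0.95})$, formula (2.1) gives, for any integer $K\geq1$,

$$(Q\psi e_\mu,\psi e_\mu)\ge2K|\hat\psi(m+K)|^2-C\sum_{|k|<\ell}\langle k\rangle^{-13}|\hat\psi(m-k)|^2-C\beta^{2.93}.$$

Multiply by $W(m)$ and sum over regular $m$. The last term contributes $O(\beta^{2.8})$. For $2\ell\le n\le\beta^{-1/100}$ and $K\le\ell$, the coefficient of $|\hat\psi(n)|^2$ is at least

$$2KW(n-K)-C\sum_{|k|<\ell}\langle k\rangle^{-13}W(n+k)\ \ge\ \Big[\frac K2(1+\delta\bar\alpha K)^{-11}-C_1\Big]W(n),$$

where $C_1$ does not depend on $K$ or $\delta$. Choose $K$ large, and then $\delta$ small, so that the bracket is at least $1$.

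The terms with $n<2\ell$ are $O(\beta^3)$, because $w$ is small there. Those with $n>\beta^{-1/100}$ are $O(\beta^3)$, because $\hat\psi$ is small there. So (5.3) implies (5.2). ∎

### 5.2. Rough estimate

We claim that, under the assumptions of Proposition 5.1,

$$\|\eta_d\|\le N^4\varepsilon\qquad\text{for }d=N^{1/2}. \tag{5.4}$$

Suppose that $\|\eta_d\|\le\beta$ for some admissible $\beta$ and some $d\ge N^{1/4}$. Put $n_0=\ell\log^3N$ and

$$w(\lambda)=\min\big(1,e^{(\lambda-n_0)/\ell}\big).$$

This weight satisfies the conditions of Lemma 5.2. By (4.11), $\int|\tau|\,dw\le C(\beta^3+N^6\varepsilon^2)$. So the part of $\psi$ with $\lambda_\mu\ge n_0$ has norm at most $C(N^3\varepsilon+\beta^{1.4})$. Since $\phi_*'$ has degree at most $d$, it follows from (5.1) that

$$\|\eta_{d'}\|\le\max\big(N^4\varepsilon,\beta^{1.2}\big),\qquad d'=d\log^7N.$$

We start with $d=N^{1/4}$ and $\beta=N^{-100}$, which is possible since $\phi$ is smooth, and iterate. After $O(\log\log N)$ steps, $\beta$ reaches $N^4\varepsilon$. During these steps

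$$d\le N^{1/4}(\log N)^{O(\log\log N)}\le N^{1/2}.$$

As $\|\eta_d\|$ is nonincreasing in $d$, this proves (5.4).

### 5.3. Sharp estimate

Now take $d=N^{1/2}$, $\beta=N^4\varepsilon$ and

$$w(\lambda)=\min\big(1,e^{(\lambda-N/4)/\ell}\big)\,w_0(\lambda-N),\qquad w_0(t)=\begin{cases}(1+\delta|t|)^{-6},&t\le0,\\(1+\delta t)^4,&t\ge0.\end{cases}$$

Lemma 5.2 applies again. We check that $\int|\tau|\,dw\le CN^2\varepsilon^2$.

* On $[0,N^{1/4}]$ the weight is $O(\varepsilon^3)$.
* On $[N^{1/4},N/4]$ it is $O(N^{-6})$, while $\tau=O(N^6\varepsilon^2)$.
* On $[N/4,\varepsilon^{-1/100}]$ we use (4.11) and $\int\omega\,dw_0<\infty$.
* Beyond this point we use $\tau(\lambda)=O(\lambda^{-\infty})$.

Since $|\hat F_N(k)|=\varepsilon^{-1}|(\psi,e_{N-k})|$, inequality (5.2) yields

$$\sum_{k\le3N/4}w_0(-k)|\hat F_N(k)|^2\le C.$$

For $k>3N/4$, (5.4) gives $|\hat F_N(k)|\le CN^4\le C\langle k\rangle^4$. So (4.7) holds, and a diagonal subsequence has a profile. Proposition 5.1 is proved. ∎

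## 6. Reconstruction of the boundary operator

Let $U_f$ denote the solution of $\mathcal LU=0$ equal to $f$ on $\Sigma_1$ and to zero on the other components.

**Proposition 6.1.** *Let $g$ be marked, let $\mathfrak a$ be any conductivity, and let $(\tilde M,\tilde g,\tilde{\mathfrak a})$ have the same P-S spectrum as $(M,g,\mathfrak a)$. Then there is a length-preserving identification of $\Sigma_1$ with a component $\tilde\Sigma_1$ of $\tilde\Sigma$ such that, for all $f\in C^\infty(\Sigma_1)$,*

$$\partial_\nu\tilde U_f=\partial_\nu U_f\ \text{ on }\Sigma_1,\qquad\int_{\tilde\Sigma\setminus\tilde\Sigma_1}|\partial_\nu\tilde U_f|^2ds=\int_{\Sigma\setminus\Sigma_1}|\partial_\nu U_f|^2ds. \tag{6.1}$$

The proof occupies the rest of this section.

### 6.1. Comparison of profiles

By Lemma 2.1 we may assume that $\tilde\alpha_\iota=\alpha_\iota$, and then $\tilde\tau=\tau$. Fix $f\in\mathcal F$. By Lemma 4.4 and Proposition 5.1, there is a sequence of frequencies along which $M$ has the profile $f$ and $\tilde M$ has some profile $F$. This holds for every choice of origin and orientation on $\tilde\Sigma_1$. Comparing the eigenvalues by Lemma 4.3, we obtain

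$$(\tilde QFe_j,Fe_j)=(Qfe_j,fe_j),\qquad|\hat F(2j)|=|\hat f(2j)|\qquad(j\in\mathbb Z). \tag{6.2}$$

**Lemma 6.2.** *The profile $F$ belongs to $H^2$, and $\|F\|=\|f\|$.*

*Proof.* Put $B(J)=\sum_k(J-k)_+|\hat F(k)|^2$. Taking $j=-J\to-\infty$ in (6.2), we see that

$$T(J):=B(J)-J\|f\|^2+(Df,f)=-\tfrac12(\tilde RFe_{-J},Fe_{-J})+O(J^{-\infty}).$$

If $|\hat F(k)|^2=O(k^p)$ as $k\to+\infty$, then $T(J)=O(J^p)$, because $\tilde R$ is smoothing.

For $p\ge1$ this gives $|\hat F(k)|^2\le B(2k)/k=O(k^{p-1})$. Starting from $p=8$, we arrive at $B(J)=O(J)$, so $F\in L_2$. It follows that $T(J)\to0$ and $\|F\|^2=\lim B(J)/J=\|f\|^2$.

The second difference of $T$ is $|\hat F(J)|^2$, so $T(J)=\sum_{k>J}(k-J)|\hat F(k)|^2$. Therefore the improvement from $p$ to $p-1$ continues for $p\le0$, and $\hat F(k)$ decays rapidly as $k\to+\infty$. The negative frequencies are controlled by (4.7). ∎

### 6.2. Matrix elements with even difference of indices

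Let $f$ contain only even frequencies. Then (6.2) and Lemma 6.2 give $|\hat F(k)|=|\hat f(k)|$ for all $k$. The contributions of $|D|-D$ to (6.2) cancel, and

$$(\tilde RFe_j,Fe_j)=(Rfe_j,fe_j)\qquad(j\in\mathbb Z). \tag{6.3}$$

For $f=1$ this says that $\tilde R_{jj}=R_{jj}$. For $k\ge1$ put $r_k(j)=R_{j,j+2k}$, and define $\tilde r_k$ similarly.

**Lemma 6.3.** *Let $k\ne l$, and let $z_1,z_2,z_3\in\mathbb C$ satisfy*

$$\operatorname{Re}\big(z_1r_k(j)+z_2r_{k+l}(j)+z_3r_l(j+2k)\big)=0\qquad(j\in\mathbb Z).$$

*Then $z_1=z_2=z_3=0$.*

*Proof.* The three terms have the form $R_{j+p,j+q}$, with distinct positive differences $q-p$. Replace $j$ by $N+j$ and use (4.8) for a mark $f$. We get the same relation for the numbers $(Qfe_{j+q},fe_{j+p})$, which equal $2|j|(fe_q,fe_p)+O(1)$ as $j\to-\infty$.

Take $f=1+ce_s$, where $s$ is one of the three differences. Then $(fe_q,fe_p)$ equals $\bar c$ if $q-p=s$, and vanishes for the other two terms. The choices $c=1$ and $c=i$ show that the corresponding coefficient is zero. ∎

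Apply (6.3) to $f=1+ce_{2k}$ with $|c|=1$. It shows that

$$\operatorname{Re}(c\,r_k)=\operatorname{Re}(c'\tilde r_k)\qquad\text{for some }|c'|=1.$$

This holds first for $c\in\mathbb Q+i\mathbb Q$, and then, by compactness, for all unimodular $c$. By Lemma 6.3, the left-hand sides span a real plane. So the real-linear map $c'\mapsto\operatorname{Re}(c'\tilde r_k)$ is injective, with this plane as its range. Consequently $c'=O_k(c)$, where $O_k$ is real-linear and preserves the unit circle. Thus $O_k(c)=u_kc$ or $O_k(c)=u_k\bar c$, with $|u_k|=1$.

Next take $f=1+c_1e_{2k}+c_2e_{2k+2l}$ with $k\ne l$ and $|c_1|=|c_2|=1$. By (6.3), for some unimodular $c_1',c_2'$ and all $j$,

$$\operatorname{Re}\big(c_1r_k(j)+c_2r_{k+l}(j)+\bar c_1c_2r_l(j+2k)\big)=\operatorname{Re}\big(c_1'\tilde r_k(j)+c_2'\tilde r_{k+l}(j)+\bar c_1'c_2'\tilde r_l(j+2k)\big).$$

Lemma 6.3 gives $c_1'=O_k(c_1)$, $c_2'=O_{k+l}(c_2)$ and $\bar c_1'c_2'=O_l(\bar c_1c_2)$. Hence

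$$O_{k+l}(zz')=O_k(z)O_l(z')\qquad(|z|=|z'|=1,\ k\neq l).$$

It follows that all the $O_k$ are of the same type, and that $u_{k+l}=u_ku_l$ for $k\ne l$. From $u_1^2u_3=u_1u_4=u_5=u_2u_3$ we get $u_2=u_1^2$, and then $u_k=u_1^k$ for all $k$.

So either $r_k=u_1^k\tilde r_k$ for all $k$, or $\bar r_k=u_1^k\tilde r_k$ for all $k$. A shift of the origin of $\tilde\Sigma_1$ by $t$ multiplies $\tilde R_{mn}$ by $e^{i(m-n)t}$, and a change of orientation conjugates it. We can therefore choose the origin and the orientation so that

$$\tilde R_{mn}=R_{mn}\qquad\text{whenever }m-n\text{ is even}. \tag{6.4}$$

### 6.3. The remaining matrix elements

Keep this choice, and take $f=1+ce_1$ with $c\in\{1,i\}$. By (6.4) and (4.10), the even Fourier coefficients of $F$ and $f$ coincide. So $F=1+G$, where $G\in H^2$ contains only odd frequencies. By (6.4) and (4.8),

$$(\tilde QFe_l,Fe_j)=(Qfe_l,fe_j)\qquad(l-j\text{ even}). \tag{6.5}$$

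Put $l=j+2p$ and let $j\to-\infty$. The left-hand side equals

$$-2l(e_{2p}F,F)-2(e_{2p}DF,F)+o(1),$$

and similarly for the right-hand side. Hence $|F|^2$ and $\bar FDF$ have the same even Fourier coefficients as $|f|^2$ and $\bar fDf$. This means that $|G|^2=1$ and $\bar GDG=1$. Therefore $G=c'e_1$ with $|c'|=1$.

The contributions of $|D|-D$ to (6.5) now cancel. Split the kernel of $R$ on $\Sigma_1\times\Sigma_1$ into its even part and its odd part $R^o$ with respect to $(x,y)\mapsto(x+\pi,y+\pi)$, and do the same for $\tilde R$. The even parts agree by (6.4), so (6.5) becomes

$$\tilde R^o(x,y)\operatorname{Re}(c'e^{is})=R^o(x,y)\operatorname{Re}(ce^{is}),\qquad s=\frac{x+y}2. \tag{6.6}$$

If $\tilde R^o\equiv0$, then $R^o\equiv0$. Otherwise, let $c'$ and $c''$ be the constants corresponding to $c=1$ and $c=i$. Then

$$\sin s\operatorname{Re}(c'e^{is})+\cos s\operatorname{Re}(c''e^{is})=0$$

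on an interval, and hence identically. At $s=\pi/2$ this gives $c'=\pm1$, so $\tilde R^o=\pm R^o$ by (6.6).

Shifting the origin by $\pi$ changes this sign and preserves (6.4). We may thus assume that $\tilde R_{mn}=R_{mn}$ for all $m,n$. This is the first equality in (6.1).

### 6.4. The other components

Now let $f\in\mathcal F$ be arbitrary. Since all the matrix elements on $\Sigma_1$ agree, (4.10) shows that $F=f$. The terms $R_{nn}$ in (4.9) cancel exactly, and for $j=0$ we obtain

$$\|\alpha^{1/2}\tilde Qf\|=\|\alpha^{1/2}Qf\|.$$

The contributions of the first component to these norms are equal. On the other components $Qf=\alpha^{-1}\partial_\nu U_f$ and $dx=\alpha\,ds$. This gives the second equality in (6.1) for $f\in\mathcal F$, and by density for all smooth $f$. Proposition 6.1 is proved. ∎

## 7. Conclusion of the proof

We use two uniqueness theorems for Calderón's problem.

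**(I)** (M. Lassas and G. Uhlmann [LU].) Suppose that nonempty open parts of the boundaries of two surfaces are identified isometrically. Suppose also that the Dirichlet-to-Neumann maps of the Laplacians agree there, for Dirichlet data supported in these parts. Then the identification extends to a conformal diffeomorphism of the surfaces. No topological assumption other than connectedness is needed.

**(II)** (K. Astala, M. Lassas and L. Päivärinta [ALP].) Suppose that two bounded measurable, symmetric, uniformly positive matrix conductivities in a bounded simply connected planar domain have the same Dirichlet-to-Neumann map. Then one is the push-forward of the other under a $W^{1,2}$ homeomorphism $\Theta$ fixing the boundary. Here

$$(\Theta_*\mathfrak a)\circ\Theta=|\det d\Theta|^{-1}\,d\Theta\,\mathfrak a\,(d\Theta)^T.$$

*Proof of Theorem 1.1.* By Proposition 3.2 we may assume that $g$ is marked. Proposition 6.1 and (I) give a diffeomorphism $\Theta:M\to\tilde M$ with $\Theta^*\tilde g=\rho^2g$ and $\rho=1$ on $\Sigma_1$. Since harmonicity is conformally invariant, $\tilde U_f\circ\Theta=U_f$. The second equality in (6.1) becomes

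$$\int_{\Sigma\setminus\Sigma_1}(\rho^{-1}-1)\,|\partial_\nu U_f|^2\,ds=0\qquad\text{for all }f\in C^\infty(\Sigma_1).$$

The functions $\partial_\nu U_f$ are dense in $L_2(\Sigma\setminus\Sigma_1)$. Indeed, let $h$ be orthogonal to all of them. The harmonic function equal to $h$ on $\Sigma\setminus\Sigma_1$ and to zero on $\Sigma_1$ then has zero Cauchy data on $\Sigma_1$, so it vanishes. Hence $\rho=1$ on all of $\Sigma$, which is (1.3). ∎

*Proof of Theorem 1.2.* The same argument applies in the space (c). The resulting map $\Theta$ is holomorphic or antiholomorphic, so $\log\rho$ is harmonic. Since $\log\rho$ vanishes on the boundary, $\rho\equiv1$, and $\Theta$ is a Euclidean isometry. ∎

*Proof of Theorem 1.3.* Let the metric of $\Omega$ be marked; this condition does not involve $\mathfrak a$. By Lemma 2.1, $\tilde\Omega$ has connected boundary, so it is simply connected. By Proposition 6.1, the two Dirichlet-to-Neumann maps agree under a length-preserving identification of the boundaries.

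Extend this identification to a diffeomorphism of the closed domains, pull $\tilde{\mathfrak a}$ back, and apply (II). We obtain a $W^{1,2}$ homeomorphism $\Theta:\Omega\to\tilde\Omega$ which preserves length on the boundary and satisfies $\Theta_*\mathfrak a=\tilde{\mathfrak a}$. Both conductivities are scalar. Taking determinants, we get $\tilde{\mathfrak a}\circ\Theta=\mathfrak a$, and then $d\Theta\,(d\Theta)^T=|\det d\Theta|\,I$ almost everywhere. So $\Theta$ is holomorphic or antiholomorphic. As in the previous proof, it is a Euclidean isometry. ∎
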